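\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\B}{\mathbf{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}[thm]{Definition}

\title[Rigidity of Ginzburg--Landau vortices]{On the rigidity of Ginzburg--Landau vortices of codimension three and higher}
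\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At large scales, an entire minimizer $u \colon \R^n \to \R^k$ of the Ginzburg--Landau energy with $k \ge 3$ resembles a homogeneous harmonic map into the sphere. If $n=k$ and this map is $x/|x|$, then $u$ is known to be the radial vortex. For $n>k$, the core of the vortex could in principle bend, split or change shape along its axis. We prove that it does not: if one blow-down of $u$ is $(x,y) \mapsto x/|x|$, then up to a rigid motion $u$ is the radial vortex, extended constantly in $y$. This is the counterpart of Savin's theorem in every codimension $k \ge 3$. We also show that near such singularities the zero sets of minimizers are $C^{1,\alpha}$ graphs, with bounds independent of the Ginzburg--Landau parameter.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Vortices of Ginzburg--Landau minimizers}

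The Ginzburg--Landau energy of a map $u \colon \Omega \to \R^k$, $\Omega \subseteq \R^n$, is
\[
E_\eps(u,\Omega) = \int_\Omega e_\eps(u), \qquad e_\eps(u) = \frac12 |\nabla u|^2 + \frac{(1-|u|^2)^2}{4\eps^2}.
\]
We call $u \in H^1_{\mathrm{loc}}$ an \textit{$\eps$-minimizer} if $|u| \le 1$ and no compactly supported perturbation lowers its energy. The bound $|u| \le 1$ is automatic when $\Omega = \R^n$ \cite{Far98}. The basic example is
\[
\R^k \times \R^{n-k} \ni (x,y) \mapsto U_\eps(x) = f(|x|/\eps) \, \frac{x}{|x|},
\]
where $f$ increases from $0$ to $1$ and is determined by the Euler--Lagrange equation. We write $U = U_1$, and $\omega = U_0 = x/|x|$ for the limit as $\eps \to 0$. Let $\cP$ be the set of affine maps $\pi \colon \R^n \to \R^k$ whose linear part has orthonormal rows. The maps $U_\eps \circ \pi$ with $\pi \in \cP$ are called \textit{straight vortices}, and the maps $\omega \circ \pi$ with $\pi \in \cP$ linear are called \textit{hedgehogs}.

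A \textit{blow-down} of a $1$-minimizer $u \colon \R^n \to \R^k$ is a limit of $u(R_j \, \cdot)$ with $R_j \to \infty$. The question studied here is whether a minimizer that has a hedgehog as a blow-down must be a straight vortex. For $k=1$ the positive answer is Savin's theorem \cite{Sav09}, the main step in his work on De Giorgi's conjecture; another proof is due to Wang \cite{Wan17}. In codimension two, De Philippis, Halavati and Pigati \cite{DHP24} proved a theorem of this kind for the abelian Higgs model. In both settings the energy concentrates on a minimal submanifold.

We consider $k \ge 3$. Then the energy does not concentrate, and blow-downs are homogeneous energy minimizing maps into $\Sph^{k-1}$. The core of the vortex carries a vanishing fraction of the energy and is governed by the field around it. The case $n=k$ was settled by Millot and Pisante \cite{MP10} for $k=3$ and by Pisante \cite{Pis11} in general, using a division trick of Mironescu \cite{Mir96}.

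\begin{thm}[\cite{MP10,Pis11}]
\label{thm:MP}
Let $k \ge 3$. The map $U$ is a $1$-minimizer in $\R^k$. Suppose that $u \colon \R^k \to \R^k$ solves $-\Delta u = (1-|u|^2)u$, that $|u| \to 1$ at infinity with degree $\pm1$, and that $E_1(u,\B_R) = \frac12 \int_{\B_R} |\nabla \omega|^2 + o(R^{k-2})$. Then $u = U$ up to a translation and an orthogonal transformation.
\end{thm}

Recent work on the radial vortex, such as its minimality in balls (Ignat and Nguyen \cite{IN26}, following Chen, Liu, Wei and Yang \cite{CLWY26} in the plane), also concerns $n=k$. For $n>k$ there are general results on the limit $\eps \to 0$ \cite{CFW26,CS89,CL22}, including uniform convergence away from the singular set of the limit map. As far as we know, neither the question above nor the structure of minimizers near that singular set has been settled for any $n > k \ge 3$.

When the boundary values are exactly those of a straight vortex, slicing gives the answer at once.

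\begin{ex}
\label{ex:slices}
Let $u = U$ outside a compact subset of $\B^k_R \times \B^{n-k}_R$. By Theorem \ref{thm:MP}, each slice $u(\cdot,y)$ has at least the energy of $U$. Hence $E_1(u) \ge E_1(U) + \frac12 \int |\nabla_y u|^2$ on this cylinder. Thus $U$ is a minimizer in $\R^n$, and it is the only one with these boundary values.
\end{ex}

A hypothesis on the blow-down gives far less. It determines the energy in $\B_R$ up to an error $o(R^{n-2})$, while a defect running along the whole core contributes only $O(R^{n-k})$.

\subsection*{Main results}

Our first result answers the question for all $n \ge k \ge 3$. It assumes neither a rate of convergence nor a bound on the energy.

\begin{thm}
\label{thm:rigidity}
Let $n \ge k \ge 3$ and let $u \colon \R^n \to \R^k$ be a $1$-minimizer. If some blow-down of $u$ is a hedgehog, then $u = U \circ \pi$ for some $\pi \in \cP$. It is enough that some blow-down lies within distance $\delta(n,k)>0$ of a hedgehog in $L^1(\B_1)$.
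\end{thm}

For $k=3,4$, the homogeneous minimizers $\R^k \to \Sph^{k-1}$ were classified by Brezis, Coron and Lieb \cite{BCL86} and by Nakajima \cite{Nak06}. In these cases symmetry at infinity is all that one needs.

\begin{cor}
\label{cor:cylindrical}
Let $k \in \{3,4\}$, $n \ge k$, and let $u \colon \R^n \to \R^k$ be a $1$-minimizer. If some blow-down of $u$ is invariant under translations along an $(n-k)$-dimensional plane, then $u$ is constant or a straight vortex.
\end{cor}

The second result is local. It corresponds to the uniform regularity of transition layers for $k=1$ \cite{CC06,Wan17}. Let $\gamma$ be the positive root of $\gamma(\gamma+k-2) = 4$ and put $\alpha_0 = \min(1,\gamma)$. Note that $\alpha_0 = 1$ for $k \le 5$.

\begin{thm}
\label{thm:regularity}
Let $n > k \ge 3$ and $0<\alpha<\alpha_0$. There are $\delta, C > 0$, depending only on $n,k,\alpha$, with the following property. Let $0 < \eps \le \frac14$, and let $u$ be an $\eps$-minimizer in $\B_1$ with
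\[
D := \int_{\B_1} |u - U_\eps| \le \delta.
\]
Then in the cylinder $\{ |x| < \frac1{10}, \ |y| < \frac1{10} \}$ the zero set of $u$ is the graph $x = h(y)$ of a smooth function on $\B^{n-k}_{1/10}$, and
\[
\|h\|_{C^{1,\alpha}} \le CD, \qquad |u(x,y) - U_\eps(x-h(y))| \le CD.
\]
\end{thm}

\begin{cor}
\label{cor:convergence}
Let $n>k\ge3$ and let $u_j$ be $\eps_j$-minimizers, $0 < \eps_j \to 0$, converging in $L^1_{\mathrm{loc}}$ to $u_0$. Near each point at which some tangent map of $u_0$ is a hedgehog, the zero sets of $u_j$ are $(n-k)$-dimensional graphs for large $j$, and they converge in $C^1$ to $\sing u_0$. For $k \in \{3,4\}$ this covers all of $\sing u_0$ except for a set of Hausdorff dimension at most $n-k-1$.
\end{cor}

Minimality is used in an essential way, and we make no claim about general critical points. Nor do we treat other blow-downs, such as the cone over the Hopf map for $(n,k) = (4,3)$ \cite{CG89}.

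\subsection*{An outline}

Our use of the degree on slices follows Mi\'skiewicz's work \cite{Mis18} on singular sets of harmonic maps, which builds on Hardt and Lin \cite{HL90}. There, every slice transversal to the axis inherits a topological obstruction, so it cannot carry less than the model singularity. A monotonicity formula then leaves no room for gaps, and flatness passes to smaller balls and to nearby centers. In \cite{Mis18} the quantity that cannot drop is the energy density. A Ginzburg--Landau minimizer has density zero everywhere, so we use instead the energy of a whole slice relative to the model, together with a monotonicity formula in the axial variables.

Section \ref{ch:preliminaries} collects standard facts and two a priori estimates. Section \ref{ch:slices} gives quantitative lower bounds for the energy of a slice. In Section \ref{ch:Liouville} we deduce that a minimizer which approaches $U_\eps$ fast enough, uniformly along the axis, equals $U_\eps$. We prove this for $\eps>0$, for $\eps=0$, and for the two linearized problems.

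In Section \ref{ch:proof}, a blow-up argument turns these four statements into an estimate near the axis which is uniform in $\eps$ (Proposition \ref{prop:nonconcentration}). This way of proving weighted estimates is familiar from \cite{PR00,Sim97}. The main results then follow by improvement of flatness, along the lines of Simon's work on cylindrical tangent cones \cite{Sim93}. Section \ref{ch:additional} contains a version of Theorem \ref{thm:rigidity} stated in terms of energy density.

\section{Preliminaries}
\label{ch:preliminaries}

Throughout, $k \ge 3$ and $m = n-k \ge 1$. We write $X = (x,y) \in \R^k \times \R^m$, $r = |x|$ and $\Sph = \Sph^{k-1}$, and call $\{r=0\}$ the axis. The component of $p \in \R^k$ orthogonal to $\omega$ is $p^T$. We fix the exponent
\[
a = \frac k2 + \frac14, \qquad \text{so that} \quad \frac74 \le a < k-1 \quad \text{and} \quad k-2a = -\frac12.
\]
Constants $C$ depend on $n$, $k$ and the other fixed data of the statement being proved, but not on $\eps$.

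\subsection*{Regularity of minimizers}

By a $0$-minimizer we mean an energy minimizing map into $\Sph$, with $e_0(u) = \frac12|\nabla u|^2$. Put $\lambda(u) = \eps^{-2}(1-|u|^2)$ if $\eps>0$, and $\lambda(u) = |\nabla u|^2$ if $\eps=0$. Every $\eps$-minimizer satisfies
\begin{equation}
\label{eq:EL}
-\Delta u = \lambda(u) u, \qquad -\eps^2 \Delta \lambda(u) + 2|u|^2 \lambda(u) = 2|\nabla u|^2,
\end{equation}
and it is smooth if $\eps>0$. The stress tensor and the currents
\begin{equation}
\label{eq:conservation}
T(u) = e_\eps(u) \, \mathrm{Id} - \nabla u \otimes \nabla u, \qquad j_\Lambda(u) = \Lambda u \cdot \nabla u \quad (\Lambda \text{ a skew matrix})
\end{equation}
are weakly divergence free. In particular $\rho^{2-n} E_\eps(u,\B_\rho(X))$ is nondecreasing in $\rho$. We shall use two further known facts.
\begin{itemize}
\item (Compactness \cite{Luc88,CL22}.) If $u_j$ are $\eps_j$-minimizers with locally bounded energies and $\eps_j \to \eps \in [0,\infty)$, then a subsequence converges in $H^1_{\mathrm{loc}}$ to an $\eps$-minimizer $u$, and $e_{\eps_j}(u_j) \to e_\eps(u)$ in $L^1_{\mathrm{loc}}$.
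\item (Small energy regularity \cite{SU82,CS89}.) There is $\eta_0(n,k)>0$ such that $\rho^{2-n}E_\eps(u,\B_\rho) \le \eta_0$ implies $\rho^2 e_\eps(u) \le C$ in $\B_{\rho/2}$.
\end{itemize}
The energy bound needed for compactness always holds. The proof adapts the projection argument of Hardt, Kinderlehrer and Lin \cite{HKL88}.

\begin{lem}
\label{lem:energy}
If $\eps \ge 0$ and $u$ is an $\eps$-minimizer in $\B_{2\rho}$, then $E_\eps(u,\B_\rho) \le C\rho^{n-2}$.
\end{lem}

\begin{proof}
Let $\rho=1$. For $\eps>0$, the gradient estimate for the Laplacian gives $e_\eps(u) \le C(1+\eps^{-2})$ in $\B_{3/2}$, so we may assume $\eps \le 1$. We claim that
\begin{equation}
\label{eq:hole}
E_\eps(u,\B_s) \le C E_\eps(u,\B_t \setminus \B_s) + C(t-s)^{-2} \quad \text{for } 1 \le s < t \le \tfrac32.
\end{equation}
This is clear if $t-s \le 2\eps$. Otherwise let $\eta$ be a smooth cut-off equal to $1$ on $\B_s$ and to $0$ outside $\B_{(s+t)/2}$. Put $\tilde u = (1-\eta)u + \eta p$, with $p \in \Sph$ fixed.

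For $|b|<\frac12$, let $\Pi_b$ project the closed unit ball of $\R^k$ onto $\Sph$ along rays from $b$. Then $|\nabla \Pi_b(z)| \le C|z-b|^{-1}$ and $|\Pi_b(z) - z| \le C(1-|z|)$. Since $k \ge 3$, the function $|z-b|^{-2}$ is integrable in $b$. By Fubini's theorem, we can choose $b$ so that $\Pi_b(\tilde u) \in H^1(\B_t)$ and $\int_{\B_t} |\nabla \Pi_b(\tilde u)|^2 \le C \int_{\B_t} |\nabla \tilde u|^2$.

Now compare $u$ in $\B_t$ with $(1-\zeta)u + \zeta \Pi_b(\tilde u)$, where $\zeta$ decreases linearly from $1$ to $0$ across $\B_t \setminus \B_{t-\eps}$ (for $\eps=0$ take $\zeta=1$). In this layer $\tilde u = u$, so both the potential and the term with $|\nabla \zeta|^2$ are bounded by $C\eps^{-2}(1-|u|)^2$. This proves \eqref{eq:hole}. Hole filling gives $E_\eps(u,\B_s) \le \vartheta E_\eps(u,\B_t) + C(t-s)^{-2}$ with $\vartheta<1$, and the usual iteration finishes the proof.
\end{proof}

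Thus every entire $1$-minimizer $u$ has blow-downs. By the monotonicity formula each blow-down $\varphi$ is homogeneous, and
\begin{equation}
\label{eq:density}
E_0(\varphi,\B_1) = \lim_{R\to\infty} R^{2-n} E_1(u,\B_R).
\end{equation}

\subsection*{The straight vortex}

The profile $f$ solves $f'' + \frac{k-1}{r} f' - \frac{k-1}{r^2} f + (1-f^2)f = 0$, with $f(0)=0$, $f'>0$ on $[0,\infty)$ and $f(\infty)=1$ \cite{FG00}. Comparison with $1 - \frac{k-1}{2r^2} \pm Cr^{-4}$ gives the standard asymptotics
\begin{equation}
\label{eq:profile}
1-f^2 = (k-1)r^{-2} + O(r^{-4}), \qquad f' = O(r^{-3}).
\end{equation}
In particular $e_\eps(U_\eps) + \lambda(U_\eps) \le C(r+\eps)^{-2}$, and $U_\eps \to \omega$ in $H^1_{\mathrm{loc}}$.

Let $J = \nabla^*\nabla - (k-2)$, acting on tangent vector fields on $\Sph$. It equals the Hodge Laplacian minus $2(k-2)$, so its spectrum is known:
\begin{equation}
\label{eq:spectrum}
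J p^T = (3-k)p^T, \qquad J(\Lambda\omega) = 0, \qquad J \ge 4 \text{ on the complement}.
\end{equation}
Here $p$ ranges over $\R^k$, $\Lambda$ over skew matrices, and the complement of these fields is taken in $L^2(\Sph)$.

The next lemma compares a minimizer with $U_\eps$ on balls where $U_\eps$ is regular. The use of the second equation in \eqref{eq:EL} goes back to \cite{BBH93}.

\begin{lem}
\label{lem:difference}
There is $\delta_0>0$ such that the following holds. Let $\eps \ge 0$, let $u$ be an $\eps$-minimizer in $B = \B_\rho(X)$ with $\rho \le \frac12(r(X)+\eps)$, and let $v = u - U_\eps$. If $\rho^{-n} \int_B |v| \le \delta_0$, then in $\B_{\rho/4}(X)$
\[
\rho^2 e_\eps(u) \le C, \qquad \rho|\nabla v| + \rho^2 |\lambda(u) - \lambda(U_\eps)| \le C \sup_B |v|.
\]
\end{lem}

\begin{proof}
Let $\rho=1$, so that $r+\eps \ge 1$ in $B$. We first claim that $e_\eps(u) \le C$ in $\B_{3/4}(X)$ if $\delta_0$ is small. Along a sequence of counterexamples with $\delta_0 \to 0$ we would have $\eps \to 0$. After translating $X$ to the origin, the limit would be a constant or a translate of $\omega$, smooth in the ball. This contradicts compactness and small energy regularity.

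Put $\mu = \lambda(u) - \lambda(U_\eps)$ and $S = \sup_B|v|$. Then $-\Delta v = \lambda(u) v + \mu U_\eps$ and $\eps^2|\mu| \le 2|v|$. This settles the case when $\eps$ is bounded below. For small $\eps$ the claim gives $|u| \ge \frac12$ in $\B_{3/4}(X)$. If $-\eps^2\Delta \xi + 2|u|^2\xi = g$ in a ball $\B_t(Y)$ there, comparison with a quadratic polynomial yields
\[
|\xi(Y)| \le 2 \sup_{\B_t(Y)} |g| + 4n\eps^2 t^{-2} \sup_{\B_t(Y)} |\xi|.
\]
Taking $\xi = \lambda(u)$, we get $\lambda(u) \le C$ in $\B_{1/2}(X)$. For $\xi = \mu$, equation \eqref{eq:EL} gives $|g| \le C(|\nabla v| + |v|)$. Hence, whenever $\B_{2t}(Y) \subseteq \B_{1/2}(X)$,
\[
\sup_{\B_t(Y)} (|\mu| + |\Delta v|) \le C \sup_{\B_{2t}(Y)} |\nabla v| + \frac{CS}{t^2},
\qquad
|\nabla v(Y)| \le Ct \sup_{\B_{2t}(Y)} |\nabla v| + \frac{CS}{t}.
\]
Let $d(Y) = \frac12 - |Y-X|$ and take $t = \tau d(Y)$ with a small constant $\tau$. The second inequality gives $\sup d|\nabla v| \le C\tau \sup d|\nabla v| + CS/\tau$. This bounds $\nabla v$, and then the first inequality bounds $\mu$.
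\end{proof}

\section{The energy of a slice}
\label{ch:slices}

In this section all maps are defined on $\R^k$.

\subsection*{Slices with values in the sphere}

If $u = \omega+v$ takes values in $\Sph$, then $2\omega\cdot v = -|v|^2$. Integration by parts on $\Sph$ shows that $|\nabla u|^2 - |\nabla\omega|^2$ and $|\nabla v|^2 - (k-1)r^{-2}|v|^2$ have the same integral over a.e.\ sphere centered at $0$. The energy of $u$ relative to $\omega$ is therefore
\[
\cV_0(v) = \frac12 \int_{\R^k} |\nabla v|^2 - (k-1)r^{-2}|v|^2.
\]
The following lemma is Lin's proof of the minimality of $x/|x|$ \cite{Lin87}, with one remainder term kept.

\begin{lem}
\label{lem:Lin}
Let $u = \omega + v \in H^1_{\mathrm{loc}}(\R^k,\Sph)$ be smooth for large $r$, with $|v| + r|\nabla v| = O(r^{-a})$ at infinity. Then $2\cV_0(v) \ge \int |(u\cdot\nabla)u|^2$. If $(u\cdot\nabla)u = 0$, then $u = \omega$ for large $r$.
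\end{lem}

\begin{proof}
Let $N(u) = (\dv u)^2 - \tr\big((\nabla u)^2\big)$. The matrix $\nabla u$ has range in $u^\perp$. Let $M_s$ and $M_a$ be the symmetric and skew parts of its restriction to $u^\perp$. Then
\[
|\nabla u|^2 - |(u\cdot\nabla)u|^2 - \frac{N(u)}{k-2} = \frac{(k-1)|M_s|^2 - (\tr M_s)^2 + (k-3)|M_a|^2}{k-2} \ge 0,
\]
while $N(\omega) = (k-2)|\nabla\omega|^2$. Moreover, $N(u)$ is the divergence of $(\dv u)u - (u\cdot\nabla)u$. For large $r$ the radial component of this field is
\[
\frac{k-1}{r} + \frac1r \dv_\Sph v^T + \frac{2(k-1)}{r}\, \omega\cdot v + O(|v||\nabla v|).
\]
The second term has mean zero on spheres and the third is quadratic in $v$. Thus $\int_{\B_L} (N(u) - N(\omega)) = O(L^{k-2-2a}) \to 0$, and the inequality follows.

Suppose that $(u\cdot\nabla)u=0$. For large $|x|$, the map $u$ is then constant along the ray $x + tp$, $t \ge 0$, where $p = u(x)$. Hence $|p - \omega(x+tp)| = O(t^{-a})$. As $a>1$, this forces $p = x/|x|$.
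\end{proof}

\subsection*{Ginzburg--Landau slices}

For $v \in H^1 \cap L^4(\R^k,\R^k)$ put
\begin{align*}
\cV_1(v) &= \int \tfrac12|\nabla v|^2 + G(x,v), \qquad G(x,v) = -\tfrac12(1-f^2)|v|^2 + \big(U\cdot v + \tfrac12|v|^2\big)^2, \\
Q(v) &= \int |\nabla v|^2 - (1-f^2)|v|^2 + 2(U\cdot v)^2.
\end{align*}
The integrand of $\cV_1$ differs from $e_1(U+v) - e_1(U)$ by the divergence of $v\cdot\nabla U$. So $\cV_1 \ge 0$ by Theorem \ref{thm:MP} and density, and consequently $Q \ge 0$ on $H^1$. The linearized equation is
\begin{equation}
\label{eq:linear}
\Delta\phi + (1-f^2)\phi - 2(U\cdot\phi)U = 0.
\end{equation}
Its decaying solutions can be found by linearizing the argument of \cite{MP10,Mir96,Pis11}.

\begin{lem}
\label{lem:kernel}
If $\phi$ solves \eqref{eq:linear} in $\R^k$ and $R^{-k}\int_{\B_R}|\phi|^2 \to 0$ as $R \to \infty$, then $\phi = \partial_p U$ for some $p \in \R^k$.
\end{lem}

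\begin{proof}
Since $\nabla U(0) = f'(0)\,\mathrm{Id}$, we may subtract some $\partial_pU$ and assume $\phi(0)=0$. In the variable $t = \log r$, the map $\psi = \phi/f$ solves
\[
\psi_{tt} + \big(k-2+2rf'/f\big)\psi_t + \Delta_\Sph\psi + (k-1)\psi - 2r^2f^2(\omega\cdot\psi)\omega = 0.
\]
Since $rf$ is increasing, the function
\[
H(t) = \int_\Sph |\psi_t|^2 - |\nabla_\Sph\psi|^2 + (k-1)|\psi|^2 - 2r^2f^2(\omega\cdot\psi)^2
\]
satisfies $H' \le -2(k-2)\int_\Sph|\psi_t|^2$. As $t \to -\infty$, the map $\psi$ converges smoothly to a linear function of $\omega$, so $H \to 0$. By the Caccioppoli inequality and \eqref{eq:profile}, the means of $|\phi|^2 + r^2|\nabla\phi|^2 + r^2(U\cdot\phi)^2$ over large dyadic annuli tend to zero. So $H \to 0$ also along a sequence $t_j \to +\infty$. It follows that $\psi_t = 0$, and then $\psi=0$ by the decay assumption.
\end{proof}

\begin{lem}
\label{lem:Poincare}
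For each $\phi \in H^1(\R^k,\R^k)$ there is $p \in \R^k$, with $p=0$ if $k \ge 5$, such that
\[
\int (1+r)^{-9/4} \, |\phi - \partial_pU|^2 \le C\,Q(\phi).
\]
\end{lem}

\begin{proof}
Write $\|\phi\|_*^2 = \int(1+r)^{-9/4}|\phi|^2$. Suppose first that $\phi$ vanishes in a large ball $\B_{R_0}$, and decompose $\phi = \phi^T + \sigma\omega$. On each sphere,
\[
\int_\Sph |\nabla_\Sph\phi|^2 - (k-1)|\phi|^2 = \int_\Sph J\phi^T\cdot\phi^T + |\nabla_\Sph\sigma|^2 + 4\sigma\dv_\Sph\phi^T.
\]
We use \eqref{eq:profile} and the inequality $4r^{-2}\sigma\dv_\Sph\phi^T \ge -\sigma^2 - 4r^{-4}(\dv_\Sph\phi^T)^2$. We also have $\int_\Sph(\dv_\Sph\phi^T)^2 \le C\int_\Sph (J+k-2)\phi^T\cdot\phi^T$ and $J \ge 3-k$. Together these give
\[
Q(\phi) \ge \int |\partial_r\phi^T|^2 + \big((3-k)r^{-2} - Cr^{-4}\big)|\phi^T|^2 + \tfrac12\sigma^2.
\]
Hardy's inequality with logarithmic remainder reads
\[
\int|\partial_r\phi^T|^2 \ge \int \Big(\frac{(k-2)^2}{4} + \frac{1}{4\log^2 r}\Big)\frac{|\phi^T|^2}{r^2}.
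\]
Since $\frac14(k-2)^2 + 3-k = \frac14(k-4)^2 \ge 0$, we get $Q(\phi) \ge \|\phi\|_*^2$ if $R_0$ is large.

For general $\phi$ and smooth cut-offs with $\chi_1^2+\chi_2^2=1$, we have
\[
Q(\chi_1\phi) + Q(\chi_2\phi) = Q(\phi) + \int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)|\phi|^2.
\]
As $Q \ge 0$, this shows that $Q(\phi) + \|\phi\|_*^2$ controls $\phi$ in $H^1_{\mathrm{loc}}$, and that
\[
\|\phi\|_*^2 \le CQ(\phi) + C\int_{\B_{2R_0}}|\phi|^2.
\]

Now suppose that $\|\phi_j\|_* = 1$ and $Q(\phi_j) \to 0$. A subsequence converges in $L^2_{\mathrm{loc}}$ to some $\phi \ne 0$ with $\|\phi\|_* \le 1$. The Cauchy--Schwarz inequality for $Q$ shows that $\phi$ solves \eqref{eq:linear}. By Lemma \ref{lem:kernel}, $\phi = \partial_pU$ with $p \ne 0$. For $k \ge 5$ this is impossible, because then $\|\partial_pU\|_* = \infty$, and the lemma is proved.

For $k \le 4$, note that $\int_{\B_1}\partial_pU$ is a fixed positive multiple of $p$. The same argument thus gives $\|\phi\|_*^2 \le CQ(\phi)$ whenever $\int_{\B_1}\phi=0$. Given any $\phi$, apply this to $\phi - \zeta_j\partial_pU$ with the appropriate $p$, where $\zeta_j$ is the logarithmic cut-off between radii $j$ and $j^2$. Since $k \le 4$, we have $Q(\zeta_j\partial_pU) = \int|\nabla\zeta_j|^2|\partial_pU|^2 \to 0$. The claim follows from Fatou's lemma.
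\end{proof}

For $A>0$, let $\cK_A$ be the set of Lipschitz maps $v \colon \R^k \to \R^k$ with $|v| + (1+r)|\nabla v| \le A(1+r)^{-a}$. The next statement will allow us to replace a slice by $U$ at a controlled cost.

\begin{prop}
\label{prop:slice}
There is $C = C(k,A)$ such that for all $v \in \cK_A$, $0 \le t \le 1$ and $\ell \ge 1$,
\[
\cV_1(tv) \le C\,\cV_1(v), \qquad \int|v|^2 \le C\big(\ell^{9/4}\,\cV_1(v) + \ell^{-1/2}\big).
\]
\end{prop}

\begin{proof}
Take $p$ from Lemma \ref{lem:Poincare}. We have $\int_{r>\ell}|v|^2 \le C\ell^{-1/2}$. The integrals of $|\partial_pU|^2$ over $\B_{2\ell}$ and over $\B_{2\ell}\setminus\B_\ell$ are both comparable to $|p|^2\ell^{k-2}$. Using the lemma first on the annulus and then on $\B_\ell$, we obtain
\begin{equation}
\label{eq:L2}
|p|^2\ell^{k-2} + \int|v|^2 \le C\big(\ell^{9/4}Q(v) + \ell^{-1/2}\big).
\end{equation}
Next, write
\[
\cV_1(tv) = \tfrac12t^2Q + t^3I_3 + t^4I_4, \qquad I_3 = \int(U\cdot v)|v|^2, \quad I_4 = \tfrac14\int|v|^4.
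\]
This is nonnegative for all real $t$, so $I_3^2 \le 2QI_4$. In particular $\cV_1(tv) \le Q+2I_4$ for $0\le t\le1$. Both claims will follow once we show that $Q + I_4 \le C\cV_1$ on $\cK_A$.

Suppose that $0 \ne v_j \in \cK_A$ and $\cV_1(v_j) = o(Q(v_j)+I_4(v_j))$. Then $\cV_1(v_j) \to 0$. A subsequence converges uniformly, in $L^2$, and weakly in $H^1$ to some $v \in \cK_A$ with $\cV_1(v)=0$. This $v$ minimizes $\cV_1$, so $U+v$ solves the Ginzburg--Landau equation. By Theorem \ref{thm:MP} it is a rigid motion of $U$. Since $v = o(1/r)$, that motion is trivial and $v=0$.

It follows that $Q_j := Q(v_j) = 2\cV_1(v_j) + o(1) \to 0$, and $Q_j>0$ by \eqref{eq:L2}. Since $a > \frac98$, we also have $\kappa_j := \sup (1+r)^{9/8}|v_j| \to 0$. Taking $\ell = Q_j^{-4/11}$ in \eqref{eq:L2}, we get $|p_j|^2 \le CQ_j^{6/11}$.

At each point, either $|v_j| \le 2|v_j - \partial_{p_j}U|$ or $|v_j| < 2|\partial_{p_j}U|$. In the first case we use Lemma \ref{lem:Poincare}. The second can occur only for $k \le 4$. Therefore
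\[
\int|v_j|^4 \le C\kappa_j^2Q_j + C\int\min\Big(\frac{|p_j|}{1+r},\frac{1}{(1+r)^a}\Big)^4 \le C\kappa_j^2Q_j + CQ_j^{12/11}|\log Q_j|.
\]
Thus $I_4(v_j) = o(Q_j)$, and so $I_3(v_j) = o(Q_j)$ as well. But then $\cV_1(v_j) = (\frac12+o(1))Q_j$, a contradiction.
\end{proof}

\section{Liouville theorems}
\label{ch:Liouville}

\subsection*{Minimizers with fast decay}

Here the lower bounds on slices are combined with monotonicity along the axis.

\begin{prop}
\label{prop:Liouville}
Let $\eps \ge 0$ and let $u$ be an $\eps$-minimizer in $\R^n$ with $|u - U_\eps| \le A(r+\eps)^{-a}$ for some $A$. Then $u = U_\eps$.
\end{prop}

The case $\eps=0$, $k=3$ also has a short direct proof. There, \cite[Lemma 5.1]{Mis18} provides a singular point whose density is at least that of $\omega$, which is also the density of $u$ at infinity. By monotonicity $u$ is homogeneous about this point. So it is a translate of $\omega$, and $u=\omega$ because $a>1$.

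\begin{proof}
By scaling we may assume $\eps \in \{0,1\}$. Let $v = u-U_\eps$. By Lemma \ref{lem:difference}, $u$ is smooth and $|\nabla v| \le Cr^{-a-1}$ for large $r$, uniformly in $y$. Define
\begin{gather*}
V(y) = \cV_\eps(v(\cdot,y)), \qquad K_{ij}(y) = \int_{\R^k}\partial_{y_i}u\cdot\partial_{y_j}u \dd x, \qquad K = \tfrac12\sum_i K_{ii}, \\
F(R) = \int_{\B^m_R}(V+K) \dd y.
\end{gather*}
By Section \ref{ch:slices}, $V \ge 0$ almost everywhere.

\medskip\noindent\textit{Step 1. Monotonicity.}
For each $Y \in C_c^\infty(\R^m,\R^m)$ we have
\begin{equation}
\label{eq:axial}
\int_{\R^m}(V+K)\dv Y - \sum_{i,j} K_{ij}\,\partial_iY^j = 0.
\end{equation}
For $\eps=1$, this follows by integrating the identity
\[
\partial_{y_j}\big(\tfrac12|\nabla v|^2 + G(x,v)\big) = \dv(\partial_{y_j}v\cdot\nabla v).
\]
For $\eps=0$, test $T(u)-T(\omega)$ with the field $(0,\chi(r/L)Y(y))$, where $\chi$ is a cut-off equal to $1$ near $0$, and let $L \to \infty$. In both cases the terms at $r \sim L$ are quadratic in $v$ and vanish in the limit.

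Radial fields $Y$ in \eqref{eq:axial} give $RF'(R) \ge mF(R) - 2\int_{\B_R^m}K$ for a.e.\ $R$. Since $V \ge 0$, the right side is at least $(m-2)F(R)$. So $R^{2-m}F(R)$ is nondecreasing, and $F \equiv 0$ will follow from
\begin{equation}
\label{eq:goal}
F(R) = o(R^{m-2}) \quad \text{as } R \to \infty.
\end{equation}

\medskip\noindent\textit{Step 2. The case $\eps=1$.}
All slices of $v$ lie in one class $\cK_{A'}$, and $F(R) \le CR^m$. Let $R$ be large, $\ell = R^{3/4}$ and $M(y) = \int|v(x,y)|^2\dd x$. Choose a shell $\Sigma = \{t<|y|<t+\ell\}$ in $\B^m_{2R}\setminus\B^m_R$ such that
\[
\int_\Sigma (V+K+\ell^{-2}M) \le \frac{C\ell}{R}\int_{\B^m_{2R}}(V+K+\ell^{-2}M).
\]
Let $\zeta(y)$ increase linearly from $0$ to $1$ across $\Sigma$ and be locally constant elsewhere. The map $v$ minimizes $\int\frac12|\nabla v|^2+G(x,v)$ under compactly supported perturbations. Since $(1-\zeta)v \in H^1\cap L^4(\R^n)$, we may compare $v$ with $\zeta v$ by approximation. By Proposition \ref{prop:slice},
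\begin{align*}
F(R) \le F(t+\ell) \le C\int_\Sigma(V+K+\ell^{-2}M)
&\le \frac{C\ell}{R}\big(\ell^{1/4}F(2R) + \ell^{-5/2}R^m\big) \\
&= CR^{-1/16}F(2R) + CR^{m-17/8}.
\end{align*}
Starting from $F(R) \le CR^m$, finitely many iterations give $F(R) \le CR^{m-17/8}$. This proves \eqref{eq:goal}. Thus $V \equiv 0$, and Proposition \ref{prop:slice} with $\ell\to\infty$ gives $v=0$.

\medskip\noindent\textit{Step 3. The case $\eps=0$.}
Let $\psi \in C_c^\infty(\R^m)$. Testing $T(u)-T(\omega)$ with $(\chi(r/L)\psi^2x,0)$ and letting $L \to \infty$, we get
\[
\int_{\R^m}\psi^2\big((k-2)V + kK\big) = 2\int_{\R^n}\psi\; r\partial_ru\cdot(\nabla\psi\cdot\nabla_y)u.
\]
Put $I(y) = \int|r\partial_ru|^2\dd x$. The right side is at most $\int 2\psi^2K + |\nabla\psi|^2I$. Hence
\begin{equation}
\label{eq:Caccioppoli}
F(R) \le CR^{-2}\int_{\B^m_{2R}}I.
\end{equation}
The integrals of $I$ over unit balls are uniformly bounded, by Lemma \ref{lem:energy} and because $2a>k$. So $F(R) \le CR^{m-2}$ for $R \ge 1$. To improve this, we claim that for every $\eta>0$ there is $C_\eta$ with
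\begin{equation}
\label{eq:I}
\int_{\B_1^m(y)}I \le \eta + C_\eta\int_{\B_1^m(y)}(V+K) \quad \text{for all } y \in \R^m.
\end{equation}

Otherwise there are translates $u_j$ of $u$ along the axis for which $\int_{\B_1^m}I \ge \eta$ and $\int_{\B_1^m}(V+K) \to 0$. A subsequence converges in $H^1_{\mathrm{loc}}$ to a $0$-minimizer $u_\infty$ with the same decay. On $\R^k\times\B_1^m$, this limit is independent of $y$ and, by Lemma \ref{lem:Lin}, satisfies $(u_\infty\cdot\nabla_x)u_\infty=0$. By the same lemma, $u_\infty=\omega$ on a nonempty open set. Both maps are real-analytic outside a closed set of dimension at most $n-3$ \cite{SU82}, whose complement is connected. So $u_\infty=\omega$. Strong convergence and uniform decay now give $\int_{\B_1^m}I \to 0$ for the maps $u_j$, a contradiction.

By \eqref{eq:I}, $\int_{\B^m_{2R}}I \le C\eta R^m + CC_\eta R^{m-2}$. With \eqref{eq:Caccioppoli} this gives \eqref{eq:goal}. Thus $V=K=0$, and the argument just used for $u_\infty$ shows that $u=\omega$.
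\end{proof}

\subsection*{Jacobi fields}

The linearization at $U$ is easy to handle.

\begin{lem}
\label{lem:linear}
If $\phi$ solves \eqref{eq:linear} in $\R^n$ and $|\phi| \le A(1+r)^{-a}$, then $\phi=0$.
\end{lem}

\begin{proof}
By interior estimates, all derivatives of $\phi$ obey a bound of the same form. Multiply the equation by $\psi(y)^2\phi$ and use $Q \ge 0$ on each slice. This gives $\int\psi^2|\nabla_y\phi|^2 \le 4\int|\nabla\psi|^2|\phi|^2$. The same holds for all $y$-derivatives of $\phi$, so $\int_{\R^k\times\B_R^m}|\nabla_y^i\phi|^2 \le C_iR^{m-2i}$. Thus $\phi$ is a polynomial in $y$, and being bounded it does not depend on $y$. By Lemma \ref{lem:kernel} we have $\phi = \partial_pU$, and $p=0$ because $a>1$.
\end{proof}

The linearization at $\omega$ needs conditions on the axis. For example, when $k=3$ the field $r^{-1}e^{-r}\cos(y_1)\,p^T$ solves equation \eqref{eq:Jacobi} below and has to be excluded.

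\begin{df}
\label{df:admissible}
Let $B$ be $\R^n$ or a ball centered at $0$. An \textit{admissible Jacobi field} in $B$ is a smooth map $\phi \colon B\setminus\{r=0\} \to \R^k$ with $\phi\cdot\omega=0$ and
\begin{equation}
\label{eq:Jacobi}
\partial_r^2\phi + \frac{k-1}{r}\partial_r\phi + \Delta_y\phi - \frac{1}{r^2}J\phi = 0,
\end{equation}
such that the functions $w(r,y) = r\int_\Sph p\cdot\phi$ and $b(r,y) = \int_\Sph\Lambda\omega\cdot\phi$ satisfy
\begin{equation}
\label{eq:flux}
\lim_{r\to0}r^{k-3}\int\psi\,\partial_rw\dd y = 0, \qquad \lim_{r\to0}r^{k-1}\int\psi\,\partial_rb\dd y = 0.
\end{equation}
This is required for all $p \in \R^k$, all skew $\Lambda$, and all smooth $\psi(y)$ with compact support in $B\cap\{r=0\}$.
\end{df}

The two conditions in \eqref{eq:flux} come from the two conservation laws \eqref{eq:conservation}.

\begin{lem}
\label{lem:blowup}
Let $B$ be a ball centered at $0$. Let $u_j$ be $\eps_j$-minimizers in $B$ such that $v_j = u_j-U_{\eps_j}$ satisfies $|v_j| \le A\beta_j(r+\eps_j)^{-a}$, where $\eps_j,\beta_j>0$ tend to $0$. Then a subsequence of $v_j/\beta_j$ converges in $L^1(B)$, and in $C^1_{\mathrm{loc}}$ away from the axis, to an admissible Jacobi field $\phi$ with $|\phi| \le Ar^{-a}$.
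\end{lem}

\begin{proof}
We work in a fixed compact subset of $B$. Let $s = r+\eps_j$, $\mu_j = \lambda(u_j)-\lambda(U_{\eps_j})$, and $\ell_j = C_0\beta_j^{1/a}$ with $C_0$ large. Where $s \ge \ell_j$, Lemma \ref{lem:difference} applies on balls of radius comparable to $s$ and gives
\begin{equation}
\label{eq:outer}
e_{\eps_j}(u_j) \le Cs^{-2}, \qquad s|\nabla v_j| + s^2|\mu_j| \le C\beta_js^{-a}.
\end{equation}
Since $-\Delta v_j = \lambda(u_j)v_j + \mu_jU_{\eps_j}$, a subsequence of $v_j/\beta_j$ converges in $C^1_{\mathrm{loc}}$ away from the axis. It converges in $L^1(B)$ because $r^{-a}$ is integrable. The limit satisfies $\phi\cdot\omega=0$, as $|u_j|^2-|U_{\eps_j}|^2 = -\eps_j^2\mu_j = o(\beta_j)$. Also, $\Delta\phi + (k-1)r^{-2}\phi$ is parallel to $\omega$, and this is equation \eqref{eq:Jacobi}. In particular $\phi$ is smooth.

Away from the axis, $(T(u_j)-T(U_{\eps_j}))/\beta_j$ and $(j_\Lambda(u_j)-j_\Lambda(U_{\eps_j}))/\beta_j$ converge to the divergence free fields
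\[
T' = (\nabla\omega:\nabla\phi)\,\mathrm{Id} - \nabla\omega\otimes\nabla\phi - \nabla\phi\otimes\nabla\omega, \qquad j' = \Lambda\phi\cdot\nabla\omega + \Lambda\omega\cdot\nabla\phi.
\]
Indeed, the difference of the potential terms is $O(\eps_j\beta_js^{-a-3})$ by \eqref{eq:outer}. Where $s \ge \ell_j$, the two quotients are bounded by $Cr^{-a-2}$ and $Cr^{-a-1}$ respectively.

Let $\chi(r)$ be a cut-off with small support, equal to $1$ near $0$. Test the two conservation laws with
\[
Z = \chi(r)\big(\psi(y)\,p,\ -(p\cdot x)\nabla\psi(y)\big) \qquad \text{and} \qquad \zeta = \chi(r)\psi(y).
\]
The field $Z$ is chosen so that the symmetric part of $\nabla Z$ is $O(r)$. Thus, after division by $\beta_j$, both integrands are dominated on $\{s \ge \ell_j\}$ by $Cr^{-a-1}$. This is integrable because $a<k-1$. By Lemma \ref{lem:energy}, the energy in the tube $\{s<\ell_j\}$ is at most $C\ell_j^{k-2}$. The tube therefore contributes $O(\ell_j^{k-1}) = o(\beta_j)$ to both identities. We conclude that $\int T':\nabla Z = 0$ and $\int j'\cdot\nabla\zeta=0$.

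Integrating by parts, we see that the fluxes of $T'Z$ and $\zeta j'$ through $\{r=t\}$ tend to $0$ with $t$. For small $r$ their radial components are
\[
\psi\Big(\frac{(p\cdot\omega)\dv_\Sph\phi}{r^2} - \frac{p\cdot\partial_r\phi}{r}\Big) \qquad \text{and} \qquad \psi\,\Lambda\omega\cdot\partial_r\phi.
\]
Since $\int_\Sph(p\cdot\omega)\dv_\Sph\phi = -\int_\Sph p\cdot\phi$, these fluxes are, up to sign, the expressions in \eqref{eq:flux}.
\end{proof}

\begin{lem}
\label{lem:expansion}
Let $\phi$ be an admissible Jacobi field in $\B_1$ with $|\phi| \le r^{-a}$. Then there is a field
\[
g = r^{-1}(p+Py)^T + \Lambda\omega,
\]
where $p \in \R^k$, $P \colon \R^m\to\R^k$ is linear, $\Lambda$ is skew and $|p|+|P|+|\Lambda| \le C$, such that
\[
\|(\phi-g)(r\,\cdot,y)\|_{L^2(\Sph)} \le C\big(|X|^2/r + r^\gamma\big) \quad \text{in } \B_{1/4}.
\]
In particular, an admissible Jacobi field in $\R^n$ with $|\phi| \le Ar^{-a}$ vanishes.
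\end{lem}

\begin{proof}
Split $\phi$ into three parts according to \eqref{eq:spectrum}. The first two are determined by the functions $w$ and $b$ of Definition \ref{df:admissible}. Let $\xi$ be one of them. By \eqref{eq:Jacobi},
\[
\partial_r^2\xi + \frac{d-1}{r}\partial_r\xi + \Delta_y\xi = 0,
\]
with $d=k-2$ for $w$ and $d=k$ for $b$. Regard $\xi$ as a function on the unit ball of $\R^d\times\R^m$, radial in the first variable. It is harmonic off $\{r=0\}$. It is bounded in $L^1$, because $|w| \le Cr^{1-a}$, $|b| \le Cr^{-a}$ and $a<k-1$.

By \eqref{eq:flux}, $\int\xi\,\Delta(\chi\psi)=0$ for products $\chi(r)\psi(y)$ as in the previous proof. Any smooth test function that is radial in the first variable is the sum of such a product and a function $\Psi$ with $|\Psi| + r|\partial_r\Psi| \le Cr^2$. Cutting $\Psi$ off near $\{r=0\}$ keeps its Laplacian bounded, so $\int\xi\Delta\Psi=0$ by dominated convergence. Thus $\xi$ is harmonic in the whole ball. Taylor's formula gives
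\[
w = w(0) + \nabla_yw(0)\cdot y + O(|X|^2), \qquad b = b(0)+O(|X|),
\]
which defines $g$ and proves the estimate for these two parts.

Let $q(r,y)$ be the $L^2(\Sph)$ norm of the third part, and put $\mathcal L = \Delta - 4r^{-2}$ in $\R^n$. Then $q \le Cr^{-a}$, and $\mathcal Lq \ge 0$ where $q>0$. We have $\mathcal Lr^\nu = (\nu(\nu+k-2)-4)r^{\nu-2}$. The roots of this quadratic are $\gamma<2$ and $\gamma_- = 2-k-\gamma$. Note that $\gamma_- < -a$: this is clear for $k \ge 5$, and $\gamma>1$ for $k=3,4$.

Fix $|y_0|<\frac14$ and let $\varrho = |X-(0,y_0)|$. Then
\[
\mathcal L(r^{-a}\varrho^{2k}) \le -c\,r^{-a-2}\varrho^{2k} + Cr^{-a}\varrho^{2k-2} \le Cr^{2k-a-2}.
\]
Since $2k-a>\gamma$, the function $S = r^{-a}\varrho^{2k} + C_1(r^\gamma - r^{2k-a})$ satisfies $\mathcal LS \le 0$ for large $C_1$. By the maximum principle, $q \le CS + \tau r^{\gamma_-}$ in $\{\varrho<\frac12\}$ for every $\tau>0$. Letting $\tau \to 0$, we get $q(r,y_0) \le Cr^\gamma$.

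For the last claim, apply the estimate to $A^{-1}R^a\phi(R\,\cdot)$. It gives $\|\phi(r\,\cdot,y)\|_{L^2(\Sph)} \le CAR^{1-a}/r$, which tends to $0$ as $R \to \infty$.
\end{proof}

\section{Regularity of the zero set}
\label{ch:proof}

In this section $\eps>0$. For an $\eps$-minimizer $u$ and $\pi \in \cP$, we measure flatness by
\[
D(z,\rho,\pi) = \rho^{-n}\int_{\B_\rho(z)}|u - U_\eps\circ\pi|.
\]
This quantity is invariant under simultaneous rescaling of $u$, $\pi$ and $\eps$. Moreover,
\begin{equation}
\label{eq:Lipschitz}
D(z,\rho,\pi') \le D(z,\rho,\pi) + C\rho^{-1}\sup_{\B_\rho(z)}|\pi'-\pi|.
\end{equation}
This is trivial if the supremum exceeds $\rho/4$. Otherwise, integrate the bound $|\nabla U_\eps| \le C/r$ along the segment from $\pi$ to $\pi'$.

\subsection*{Non-concentration near the axis}

The next estimate shows that the core cannot deviate from the model unless the surrounding field does. It requires no smallness assumption.

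\begin{prop}
\label{prop:nonconcentration}
If $u$ is an $\eps$-minimizer in $\B_1$ and $\pi \in \cP$, then
\[
\min(1,|\pi|+\eps)^a\,|u-U_\eps\circ\pi| \le C(n,k)\,D(0,1,\pi) \quad \text{in } \overline{\B}_{1/2}.
\]
\end{prop}

\begin{proof}
Write $v = u-U_\eps\circ\pi$, $d = 1-|X|$ and $s = |\pi|+\eps$. It suffices to bound
\[
M = \max_{\B_1}\ d^n\min(1,s/d)^a\,|v|
\]
by $C\int_{\B_1}|v|$. Suppose that $\int_{\B_1}|v_j| = o(M_j)$ for a sequence of minimizers with $M_j>0$. Let $X_j$ be a maximum point, and let $d_j$, $s_j$ and $\beta_j \le 2$ be the values of $d$, $s$ and $|v_j|$ there.

Suppose first that $s_j \ge cd_j$ along a subsequence, with $0<c\le1$. On the ball of radius $\rho_j = cd_j/2$ about $X_j$ we have $|v_j| \le C\beta_j$, while the mean of $|v_j|$ is $o(\beta_j)$. Lemma \ref{lem:difference} gives $|\nabla v_j| \le C\beta_j/\rho_j$ on a quarter of this ball. This contradicts $|v_j(X_j)| = \beta_j$.

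Hence $s_j/d_j \to 0$. Move the point of $\{\pi_j=0\}$ nearest to $X_j$ to the origin, choose coordinates so that $\pi_j = x$, and take $s_j$ as the unit of length. Keeping the same notation, we have
\[
X_j = (x_j,0), \qquad |x_j|+\eps_j = 1, \qquad |v_j(X_j)| = \beta_j, \qquad |v_j| \le 2\beta_j(r+\eps_j)^{-a},
\]
the last inequality on balls that exhaust $\R^n$. We may assume that $\eps_j\to\eps$, $\beta_j\to\beta$ and $X_j \to X_\infty$. There are four cases.
\begin{enumerate}[(a)]
\item If $\eps>0$ and $\beta>0$, a subsequence of $u_j$ converges locally smoothly to an entire $\eps$-minimizer that differs from $U_\eps$ at $X_\infty$. This contradicts Proposition \ref{prop:Liouville}.
\item If $\eps>0$ and $\beta=0$, a subsequence of $v_j/\beta_j$ converges locally smoothly to a nonzero solution of the equation linearized at $U_\eps$. After rescaling, this contradicts Lemma \ref{lem:linear}.
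\item If $\eps=0$ and $\beta>0$, then $u_j\to\omega$ in $H^1_{\mathrm{loc}}$, by compactness and Proposition \ref{prop:Liouville}. Since $|x_j| \to 1$, Lemma \ref{lem:difference} bounds $\nabla v_j$ near $X_\infty$. So $v_j(X_j) \to 0$, contrary to $\beta>0$.
\item If $\eps=\beta=0$, Lemma \ref{lem:blowup} and a diagonal argument give an admissible Jacobi field in $\R^n$ with $|\phi| \le 2r^{-a}$ and $|\phi(X_\infty)|=1$. This contradicts Lemma \ref{lem:expansion}. \qedhere
\end{enumerate}
\end{proof}

\subsection*{Passing to smaller scales}

From now on $0<\alpha<\alpha_0$ is fixed, and constants may depend on it.

\begin{lem}
\label{lem:decay}
There are $0<\delta_1\le\theta<1$ and $C$ such that the following holds. Let $u$ be an $\eps$-minimizer in $\B_1$ with $u(0)=0$. Assume that $\eps \le \delta_1$ and $D := D(0,1,\pi) \le \delta_1$. Then there is $\pi' \in \cP$ with
\[
\sup_{\B_1}|\pi'-\pi| \le CD, \qquad D(0,\theta,\pi') \le \theta^\alpha D.
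\]
\end{lem}

\begin{proof}
We choose $\theta$ and $C$ below, depending only on $n,k,\alpha$. Suppose that there are counterexamples $u_j,\pi_j$ with $\eps_j\to0$ and $0<D_j\to0$. At the origin, Proposition \ref{prop:nonconcentration} gives
\[
\min(1,|\pi_j(0)|)^a f(|\pi_j(0)|/\eps_j) \le CD_j,
\]
so $\pi_j(0)\to0$. After rigid motions we may assume that $\pi_j=x$ and that the balls are centered at points $z_j\to0$.

By the same proposition, $|u_j-U_{\eps_j}| \le CD_j(r+\eps_j)^{-a}$ in $\B_{1/3}$. By Lemma \ref{lem:blowup}, a subsequence of $(u_j-U_{\eps_j})/D_j$ converges in $L^1(\B_{1/3})$ to an admissible Jacobi field $\phi$ with $|\phi| \le Cr^{-a}$. Lemma \ref{lem:expansion}, rescaled, gives a field $g = r^{-1}(p+Py)^T+\Lambda\omega$ with bounded coefficients such that
\[
\theta^{-n}\int_{\B_{2\theta}}|\phi-g| \le C\theta^{\alpha_0} \le \tfrac12\theta^\alpha.
\]
The last inequality fixes $\theta < \frac1{24}$.

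The field $g$ is an infinitesimal motion of $\omega$. Let $\pi_j'(X)$ be $D_jp$ plus the first $k$ components of
\[
\exp\left(D_j\begin{pmatrix}\Lambda & P\\ -P^* & 0\end{pmatrix}\right)X.
\]
Then $\pi_j' \in \cP$ and $\pi_j' = x + D_j(p+Py+\Lambda x) + O(D_j^2)$ on bounded sets. As $\nabla U_{\eps_j}\to\nabla\omega$ in $L^1_{\mathrm{loc}}$, we have $(U_{\eps_j}\circ\pi_j' - U_{\eps_j})/D_j \to g$ in $L^1_{\mathrm{loc}}$. So $\pi_j'$ has both required properties for large $j$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:all-scales}
There are $\delta_2, C>0$ such that the following holds. Let $u$ be an $\eps$-minimizer in $\B_\rho(z)$ with $u(z)=0$. Assume that $\eps\le\rho$ and $D := D(z,\rho,\pi) \le \delta_2$. Then there is $\pi_z \in \cP$ with $\pi_z(z)=0$ such that
\begin{enumerate}[(a)]
\item $|\pi_z-\pi| \le C\rho D$ in $\B_\rho(z)$,
\item $D(z,s,\pi_z) \le C(s/\rho)^\alpha D$ for $\eps \le s \le \rho$,
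\item $\eps^i|\nabla^i(u-U_\eps\circ\pi_z)| \le C(\eps/\rho)^\alpha D$ in $\B_{\eps/2}(z)$, for $i=0,1,2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z=0$ and $\rho=1$, and let $N \ge 0$ be the least integer with $\eps>\delta_1\theta^N$. Then $\eps \le \theta^N < \eps/\delta_1$. Applying Lemma \ref{lem:decay} $N$ times, we get $\pi_0=\pi,\pi_1,\ldots,\pi_N$ with
\[
D(0,\theta^j,\pi_j) \le \theta^{j\alpha}D, \qquad \sup_{\B_{\theta^j}}|\pi_{j+1}-\pi_j| \le C\theta^{j(1+\alpha)}D.
\]
At scale $\eps$, the difference $u-U_\eps\circ\pi_N$ solves a linear elliptic system whose coefficients are locally bounded in $C^1$. Interior estimates give (c) for $\pi_N$.

Since $u(0)=0$ and $f'(0)>0$, it follows that $|\pi_N(0)| \le C\eps^{1+\alpha}D$ if $\delta_2$ is small. So (c) also holds for $\pi_z := \pi_N-\pi_N(0)$. Summing the increments of the constant and linear parts separately, we get $|\pi_z-\pi_j| \le C\theta^{j(1+\alpha)}D$ in $\B_{\theta^j}$ for all $j \le N$. This gives (a) and, by \eqref{eq:Lipschitz}, also (b).
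\end{proof}

\subsection*{Changing the center}

It remains to compare the models $\pi_z$ at different zeros.

\begin{proof}[Proof of Theorem \ref{thm:regularity}]
Let $\Gamma$ be the zero set of $u$ in the cylinder. For $|x|=\frac1{10}$ and $|y|<\frac1{10}$, Proposition \ref{prop:nonconcentration} gives $|u-U_\eps| \le CD < f(\frac25) \le |U_\eps|$. So $u(\cdot,y)$ has degree one on this sphere, and every slice of the cylinder meets $\Gamma$.

For $z \in \Gamma$, apply Proposition \ref{prop:all-scales} with $\rho=\frac12$ and $\pi=x$. By (a), the point $z$ lies within distance $CD$ of the axis, and $|\nabla\pi_z-\nabla\pi| \le CD$. In particular $\Gamma$ has diameter at most $\frac14$. By (c) and the implicit function theorem, there is $c>0$ such that the zero set in $\B_{c\eps}(z)$ is a smooth graph over $\{\pi_z=0\}$. Its slope is at most $C\eps^\alpha D$ and its curvature is at most $C\eps^{\alpha-1}D$.

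We claim that for all $z,z' \in \Gamma$,
\begin{equation}
\label{eq:two-points}
|\pi_z(z')| \le CD|z-z'|, \qquad \operatorname{dist}(T_z\Gamma,T_{z'}\Gamma) \le CD|z-z'|^\alpha.
\end{equation}
We have just seen this for $|z-z'|<c\eps$. Otherwise let $s = \max(|z-z'|,\eps)$, which is comparable to $|z-z'|$. By (b),
\[
D(z',s,\pi_z) \le 2^nD(z,2s,\pi_z) \le Cs^\alpha D.
\]
Apply Proposition \ref{prop:all-scales} once more, in $\B_s(z')$ and starting from $\pi_z$. Part (a) gives $|\pi_z(z')| \le Cs^{1+\alpha}D$. Parts (a) and (c) give $|\eps\nabla u(z') - f'(0)\nabla\pi_z| \le Cs^\alpha D$. Since $T_{z'}\Gamma = \ker\nabla u(z')$, this proves \eqref{eq:two-points}.

The first inequality in \eqref{eq:two-points} implies $|x-x'| \le CD|z-z'|$. So each slice contains exactly one zero, and $\Gamma$ is the graph of a smooth function $h$ with $|h|+|\nabla h| \le CD$. The second inequality bounds the H\"older seminorm of $\nabla h$.

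Finally, take $X=(x,y)$ in the cylinder, and put $z=(h(y),y)$ and $s = \max(\eps,2|X-z|) \le \frac12$. Then $|\pi_z(X)-(x-h(y))| \le CD|x-h(y)|$, and therefore
\[
|U_\eps(\pi_z(X))-U_\eps(x-h(y))| \le CD, \qquad |\pi_z(X)|+\eps \ge s/4.
\]
Proposition \ref{prop:nonconcentration} in $\B_s(z)$, together with (b), gives $|u(X)-U_\eps(\pi_z(X))| \le CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
We may assume $n>k$, since adding a dummy variable preserves minimality, as in Example \ref{ex:slices}. Take $\alpha=\alpha_0/2$, and choose coordinates in which the hedgehog is $\omega$. There are $R_j\to\infty$ with $D(0,R_j,x) \le 2\delta$.

If $\delta$ is small, Theorem \ref{thm:regularity} shows that $u$ has a zero $z$. For large $j$ we have $D(z,R_j/2,x) \le 2^{n+1}\delta \le \delta_2$. Proposition \ref{prop:all-scales} gives $\pi^j \in \cP$ with $\pi^j(z)=0$ and
\[
D(z,s,\pi^j) \le C(s/R_j)^\alpha \quad \text{for } 1 \le s \le R_j/2.
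\]
A subsequence of $\pi^j$ converges to some $\pi \in \cP$. Then $D(z,s,\pi)=0$ for all $s \ge 1$, that is, $u = U\circ\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cylindrical}]
The blow-down comes from a homogeneous map $\R^k\to\Sph$, which is again minimizing \cite[Lemma 2.1]{HL90}. This map is smooth away from $0$, by \cite{SU82} for $k=3$ and by \cite{SU84} for $k=4$. By \cite{BCL86} and \cite{Nak06} respectively, it is constant or of the form $Ox/|x|$ with $O \in O(k)$. In the first case $u$ is constant, by \eqref{eq:density} and monotonicity. In the second case Theorem \ref{thm:rigidity} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convergence}]
Rescale and rotate a suitable ball around the given point, so that $\int_{\B_1}|u_0-\omega|$ is as small as we wish. Theorem \ref{thm:regularity} then applies to $u_j$ for large $j$ and gives functions $h_j$ bounded in $C^{1,\alpha}$. If a subsequence converges in $C^1$ to $h_0$, then $u_0$ is uniformly close to $\omega(x-h_0(y))$ in the cylinder. So $u_0$ is discontinuous on the graph of $h_0$, and it is regular off this graph by Lemma \ref{lem:difference}. This identifies $h_0$, so the whole sequence converges.

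By the stratification of \cite{SU82}, all singular points outside a set of dimension at most $n-k-1$ have a nonconstant tangent map that is invariant along an $(n-k)$-dimensional plane. For $k \in \{3,4\}$ such a map is a hedgehog, as in the previous proof.
\end{proof}

\section{Additional results}
\label{ch:additional}

For $k=3$, the hypothesis of Theorem \ref{thm:rigidity} can be replaced by a topological condition and a bound on the energy. Let $\Theta = E_0(\omega,\B_1)$.

We use the following consequence of \cite[Lemmas 5.3 and 6.1]{Mis18}. For each $\eta>0$ there is $\delta'>0$ with this property: if $\varphi \colon \R^n\to\Sph^2$ is energy minimizing, has a hedgehog as a tangent map at $0$, and satisfies $E_0(\varphi,\B_1) \le \Theta+\delta'$, then $\varphi$ is within distance $\eta$ of a hedgehog in $H^1(\B_1)$.

\begin{prop}
There is $\delta'(n)>0$ such that the following holds. Let $u \colon \R^n\to\R^3$ be a $1$-minimizer. Assume that some blow-down $\varphi$ of $u$ has nonzero degree on a round $2$-sphere disjoint from $\sing\varphi$, and that
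\[
\lim_{R\to\infty}R^{2-n}E_1(u,\B_R) \le \Theta+\delta'.
\]
Then $u$ is a straight vortex.
\end{prop}

\begin{proof}
The flat $3$-ball spanned by the sphere contains a singular point of $\varphi$, and so does every nearby parallel ball. Hence $\cH^{n-3}(\sing\varphi)>0$. As in the proof of Corollary \ref{cor:convergence}, $\varphi$ has a hedgehog as a tangent map at some point $Y$.

By monotonicity and \eqref{eq:density}, the maps $\varphi(Y+R\,\cdot) = \varphi(Y/R+\cdot)$ have energy at most $\Theta+\delta'$ in $\B_1$. So each of them is within distance $\eta$ of a hedgehog. Letting $R\to\infty$, we see that the same is true of $\varphi$. For small $\eta$, Theorem \ref{thm:rigidity} applies.
\end{proof}

\end{document}
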